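\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\lea}{\lessapprox}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Triple Products]{$\SO_0(1,d+1)$ triple products:\\
Weyl Bounds and Sharp Mean Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use bulk-to-boundary propagators to estimate the spectral coefficients of a product of two fixed Laplace eigenfunctions on a hyperbolic manifold of dimension $d+1$, with $d>1$. The conformal 3-point function reduces the problem to a boundary 4-point function tested on wave packets, which we bound by induction on scales. The result is a subconvex bound in every dimension, with the Weyl exponent for $d\le4$. The sum of the normalized squared coefficients up to frequency $T$ is $O(T^{\max(d+1,2d-2)+\eps})$, and this exponent is optimal. In particular, the analogue of the Lindel\"of hypothesis is false for $d\ge4$. We also obtain the Weyl bound for unramified triple product $L$-functions over every number field.
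\end{abstract}
\maketitle

\section{Introduction and the Main Result}
\label{sec:intr}

Triple products are the coefficients that appear when a product of two Laplace eigenfunctions is expanded in eigenfunctions. On arithmetic hyperbolic manifolds of dimension 2 and 3 their squares are, up to normalization, central values of $L$-functions of degree 8. When two factors are fixed and the frequency of the third grows, they decay exponentially. The rate was found by Sarnak \cite{Sarnak}, Bernstein and Reznikov \cite{BR99}, and Kr\"otz and Stanton \cite{KS}. The remaining problem is to find the power of the frequency that multiplies the exponential. It contains the subconvexity problem for these $L$-functions. We consider it here for manifolds of dimension $d+1$ with $d>1$.

Let $\Gamma$ be a lattice in $G=\SO_0(1,d+1)$ and let $M=\Gamma\backslash H_{d+1}$. Fix two bounded non-constant eigenfunctions $\phi_1,\phi_2$ on $M$. Let $\psi_j$ be orthonormal eigenfunctions in $L^2(M)$ with eigenvalues $d^2/4+t_j^2$. For $t_j\ge1$ put
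\begin{equation}\label{bj}
b_j=t_j^{3-d}\,e^{\pi t_j}\,\Big|\int_M\phi_1\phi_2\psi_j\Big|^2 .
\end{equation}
The prefactor compensates for a Clebsch--Gordan coefficient. The analogue of the Lindel\"of hypothesis is $b_j\ll t_j^\eps$.

Surfaces have received most of the attention. For $d=1$, Bernstein and Reznikov proved the convexity bound $\sum_{t_j\le T}b_j\ll T^2$ \cite{BR04}, and then the subconvex bound $b_j\ll t_j^{5/3+\eps}$ \cite{BR10}. The Weyl exponent $4/3$ was reached by Blomer, Jana and Nelson for the modular group \cite{BJN}, and by Adve et al.\ for general lattices when the fixed forms are holomorphic \cite{Adve}. The method of \cite{BR04} was carried to higher dimensions by Deitmar \cite{Deitmar}. There the convexity bound is $T^{2d}$, although a compact $M$ has only about $T^{d+1}$ eigenvalues with $t_j\le T$. We know of no earlier subconvex bound for a general lattice with $d>1$; see, however, the comment on \cite{KS} below. For Hecke eigenforms over number fields, amplification saves a small power \cite{MV,HMN}.

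Our starting point is the method by which Krasnov and Louko computed the Racah coefficients of $G$ \cite{KL}. They split bulk-to-bulk propagators into bulk-to-boundary ones, take the bulk integrals explicitly, and remove the volume of $G$ by fixing three boundary points. What is left is a question about a boundary 4-point function. The same steps bound a sum of the $b_j$ by the boundary 4-point function of $\phi_1$ and $\phi_2$. On $M$ this function cannot be computed, but conformal invariance is enough to estimate it on wave packets. This gives our main result.

\begin{theorem}\label{thm:main}
Let $d>1$ and $\eps>0$. For $T\ge1$ and $T^{1/3}\le U\le T$,
\begin{equation}\label{result}
\sum_{|t_j-T|\le U}b_j\ \ll\ T^{d+\eps}\,U\,
\Big[(T/U)^{(d-1)/2}+T^{d-3}\Big].
\end{equation}
The constant depends on $M,\phi_1,\phi_2,\eps$. In particular,
\begin{equation}\label{conseq}
\sum_{t_j\le T}b_j\ll T^{\max(d+1,\,2d-2)+\eps},\qquad
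b_j\ll\begin{cases}t_j^{4d/3+\eps},&d\le4,\\ t_j^{2d-8/3+\eps},&d\ge4.\end{cases}
\end{equation}
\end{theorem}

The exponent of the mean value is optimal in every dimension.

\begin{theorem}\label{thm:sharp}
Let $d>1$, let $M$ be compact, let the $\psi_j$ form a basis, and let $\phi_1=\phi_2=\phi$ be real. Then
\[
\limsup_{T\to\infty}\,T^{-d-1}\sum_{t_j\le T}b_j>0 .
\]
If $\phi$ has non-zero integral over a closed totally geodesic hypersurface of $M$, then also
\[
\limsup_{T\to\infty}\,T^{2-2d}\sum_{t_j\le T}b_j>0 .
\]
\end{theorem}

Compact manifolds with such a hypersurface exist in every dimension \cite{Millson}. Each has a $\phi$ as required, since the measure carried by the hypersurface is not a multiple of the volume. For $d\ge4$ the second term of \eqref{result} dominates. Adding up windows, we see that its exponent cannot be lowered for any window length $U=T^\alpha$, $1/3\le\alpha\le1$. We do not claim that the individual bounds in \eqref{conseq} are optimal, nor the bounds for short windows when $d=2,3$.

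The proof applies to products of Lorentz groups one factor at a time. It therefore extends the Weyl bound of \cite{BJN} for Maass forms from $\mathbb Q$ to all number fields.

\begin{theorem}\label{thm:L}
Let $F$ be a number field. Let $\pi_1,\pi_2,\pi$ be cuspidal automorphic representations of $\PGL_2$ over $F$, spherical at every place. If $\mathcal C$ is the analytic conductor of $\pi_1\times\pi_2\times\pi$, then
\[
L(\tfrac12,\pi_1\times\pi_2\times\pi)\ll_{F,\pi_1,\pi_2,\eps}\mathcal C^{1/6+\eps}.
\]
\end{theorem}

From the case of surfaces one might expect $b_j\ll t_j^\eps$ to hold on average in all dimensions. By \eqref{conseq} this is true for compact $M$ with $d=2,3$. For $d\ge4$ it is false: in the examples above, Theorem \ref{thm:sharp} and Weyl's law give $b_j\gg t_j^{d-3}$ for infinitely many $j$. The reason is that the analytic continuation of $\phi$ is exceptionally large near the hypersurface.

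This has to be compared with the section on invariant seminorms in \cite{KS}. It is stated there that in rank one the invariant Sobolev norm of an analytically continued vector is comparable to its Hilbert norm. Read literally, this would give the mean value exponent $d+1$ for all $d>1$. But the comparison cannot hold in that form. On $H_3$, with $r$ the signed distance to a plane, $\cos(tr)/\cosh r$ is a bounded eigenfunction. Its value at $r=i(\pi/2-\delta)$, which the invariant norm dominates, is of order $\delta^{-1}$, while the Hilbert norm is of order $\delta^{-1/2}$. The exponential rate in \cite{KS} is not affected, and we use none of the results of that paper.

Several ingredients come from elsewhere. The use of positivity and fourth moments to bound triple products is due to Bernstein and Reznikov \cite{BR10}. Our estimate of the fourth moment is modelled on Fourier restriction theory. It uses the $L^4$ orthogonality of Fefferman and C\'ordoba \cite{Fefferman,Cordoba}, the bilinear reduction of \cite{TVV}, and induction on scales as in \cite{Wolff}. Euclidean frequencies are replaced by approximate eigenvalues of the Lie algebra, in the spirit of \cite{NV}. The lower bounds use the analytic continuation of \cite{Sarnak,BR99}.

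The paper is arranged as follows. Section \ref{sec:prop} transfers eigenfunctions to the boundary, and section \ref{sec:3pt} expresses $b_j$ through the 3-point function. Wave packets are introduced in section \ref{sec:packets}. Section \ref{sec:4pt} contains the main estimate, that of the 4-point function. The three theorems are proved in sections \ref{sec:upper}, \ref{sec:lower} and \ref{sec:L}. Two appendices contain a partition of unity and a stationary phase computation.

\section{Bulk-to-boundary propagators}
\label{sec:prop}

In sections \ref{sec:prop}--\ref{sec:upper} and in the appendices we also allow $d=1$, with $G=\PGL_2(\RR)$. This case is needed for the real places in Theorem \ref{thm:L}.

Let $I_\Delta$ be the space of smooth functions on the future light cone that are homogeneous of degree $-\Delta$. We take $C^\ell$ norms on the section $S^d$ of the cone, and we compute on the flat section $\RR^d$. There
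\[
(gf)(x)=|(g^{-1})'(x)|^{\Delta}f(g^{-1}x),
\]
where $|g'|$ is the conformal factor. We put $\bar\Delta=d-\Delta$. In the upper half-space model the bulk-to-boundary propagator is
\[
K_\Delta(\xi,x)=\frac{\xi_0^\Delta}{(\xi_0^2+|\xi-x|^2)^\Delta}.
\]
It satisfies $gK_\Delta(\xi,\cdot)=K_\Delta(g\xi,\cdot)$. We fix a base point $o$ and write $k_\Delta=K_\Delta(o,\cdot)$. For points at distance $r$, the bulk-to-bulk propagator of \cite{KL} is
\begin{equation}\label{split}
\int_{\RR^d}K_\Delta(\xi,x)K_{\bar\Delta}(\xi',x)\,dx
=\frac{\pi^{d/2}\Gamma(d/2)}{\Gamma(d)}\,\Phi_\Delta(r),
\end{equation}
where $\Phi_\Delta(r)={}_2F_1(\Delta,\bar\Delta;\frac{d+1}2;-\sinh^2\frac r2)$ is the spherical function.

Functions on $H_{d+1}$ are regarded as functions on $G$, and functions on $M$ as functions on $X=\Gamma\backslash G$. The group acts on them by right translations.

\begin{lemma}\label{lem:boundary}
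Let $\re\Delta\ge d/2$. There are $\ell$ and $B$ with the following property. For every bounded function $\phi$ on $H_{d+1}$ with Laplace eigenvalue $\Delta\bar\Delta$, there is a $G$-map $\nu$ from $I_\Delta$ to the bounded continuous functions on $G$ such that
\[
\nu k_\Delta=\phi,\qquad \|\nu f\|_\infty\le B\|\phi\|_\infty\|f\|_{C^\ell}.
\]
Each $\nu f$ is a uniform limit of linear combinations of right translates of $\phi$.
\end{lemma}

\begin{proof}
For $\re\Delta\ge d/2$, an eigenfunction of at most exponential growth has the form $\phi(\xi)=D_\phi(K_\Delta(\xi,\cdot))$ for a unique distribution $D_\phi$ \cite{Lewis,BS}. By uniqueness, the span of the functions $K_\Delta(\xi,\cdot)$ is dense in $I_\Delta$. For $f$ in this span, $D_\phi(f)$ is a finite combination of values of $\phi$. Hence the sets
\[
\{\phi:\ |D_\phi(f)|\le\ell\,\|f\|_{C^\ell}\text{ for all }f\},\qquad \ell=1,2,\dots,
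\]
are closed in the Banach space of bounded eigenfunctions. They are convex and symmetric, and they cover that space. By Baire's theorem one of them contains a ball about $0$. Now put $\nu f(g)=D_\phi(gf)$, and note that $D_\phi\circ g$ is the distribution of $\xi\mapsto\phi(g\xi)$.
\end{proof}

We write the eigenvalues of $\phi_1,\phi_2$ as $\Delta_i\bar\Delta_i$, with $\sigma_i=\re\Delta_i\in[d/2,d)$. The lemma gives $G$-maps $\nu_i:I_{\Delta_i}\to L^\infty(X)$.

For $\psi_j$ we use \eqref{split} with $\Delta=d/2+it_j$, so that $K_{\bar\Delta}$ is the complex conjugate of $K_\Delta$. The inner product $\langle g\psi_j,g'\psi_k\rangle$ is $\delta_{jk}\Phi_\Delta(r)$, where $r$ is the distance from $go$ to $g'o$. Therefore $gk_\Delta\mapsto g\psi_j$ extends to a $G$-map $\iota_j:L^2(\RR^d)\to L^2(X)$. It is a multiple of an isometry, by a factor depending only on $d$. The ranges of the $\iota_j$ are mutually orthogonal.

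\section{3-point function and gauge fixing}
\label{sec:3pt}

Put $x_{ij}=|x_i-x_j|$ and
\[
\Pi(x_1,x_2,x_3)=x_{12}^{\Delta_1+\Delta_2-\Delta_3}\,
x_{13}^{\Delta_1+\Delta_3-\Delta_2}\,x_{23}^{\Delta_2+\Delta_3-\Delta_1}.
\]
The 3-point function is \cite[section 4]{KL}
\begin{equation}\label{3pt}
\int_{H_{d+1}}\prod_{i=1}^3K_{\Delta_i}(\xi,x_i)\,d\xi
=\frac{C(\Delta_1,\Delta_2,\Delta_3)}{\Pi(x_1,x_2,x_3)},
\end{equation}
where
\[
C=\frac{\pi^{d/2}\,\Gamma(\frac{\Delta_1+\Delta_2+\Delta_3-d}2)
\Gamma(\frac{\Delta_1+\Delta_2-\Delta_3}2)\Gamma(\frac{\Delta_1+\Delta_3-\Delta_2}2)
\Gamma(\frac{\Delta_2+\Delta_3-\Delta_1}2)}{2\,\Gamma(\Delta_1)\Gamma(\Delta_2)\Gamma(\Delta_3)}.
\]
The integral converges absolutely when the four arguments in the numerator have positive real parts. This holds for our $\Delta_1,\Delta_2$ and $\Delta_3=d/2+it$. For $t\ge1$, Stirling's formula gives
\begin{equation}\label{stirling}
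|C(\Delta_1,\Delta_2,d/2\pm it)|\asymp t^{\sigma_1+\sigma_2-(d+3)/2}e^{-\pi t/2}.
\end{equation}

An invariant trilinear form on $I_{\Delta_1}\times I_{\Delta_2}\times I_{\Delta_3}$ is given by
\begin{equation}\label{T}
\cT(f_1,f_2,f_3)=\int f_1(x_1)f_2(x_2)f_3(x_3)\,\Pi(x_1,x_2,x_3)\,
\frac{dx_1dx_2dx_3}{x_{12}^dx_{13}^dx_{23}^d}.
\end{equation}
The group is transitive on triples of distinct points, with compact stabilizer. The invariant measure in \eqref{T} is therefore the image of a Haar measure \cite[Appendix B]{KL}. When $f_i=k_{\Delta_i}$, we may fix the three boundary points and integrate over the bulk point instead. By \eqref{3pt},
\begin{equation}\label{gauge}
\cT(k_{\Delta_1},k_{\Delta_2},k_{\Delta_3})=\mathrm{const}\cdot C(\Delta_1,\Delta_2,\Delta_3),
\end{equation}
with a positive constant depending only on $d$. Other derivations of this value are in \cite{BR04,Deitmar}. Replacing the $\Delta_i$ by their real parts shows that \eqref{T} converges absolutely.

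We use the following uniqueness theorem. If $0<\re\Delta_i<d$ and none of the numbers $\Delta_1\pm\Delta_2\pm\Delta_3$ is real, then every continuous invariant trilinear form is a multiple of $\cT$. This is proved in \cite{CO} for $d>1$ and in \cite{Loke} for $d=1$. For large $t_j$ it gives numbers $c_j$ such that
\begin{equation}\label{cj}
\int_X\nu_1f_1\cdot\nu_2f_2\cdot\iota_jf_3=c_j\,\cT(f_1,f_2,f_3).
\end{equation}
By \eqref{gauge} and \eqref{stirling},
\begin{equation}\label{bc}
b_j\asymp|c_j|^2\,t_j^{2(\sigma_1+\sigma_2-d)}.
\end{equation}

Fix $f_1,f_2$ with disjoint supports, and let $\mathcal Y$ be a bounded open set away from both supports. For $f_3$ supported in $\mathcal Y$, write $\cT(f_1,f_2,f_3)=\int f_3(y)J_t(y)\,dy$. The inequalities of Bessel and H\"older give
\begin{equation}\label{bessel}
\sum_j|c_j|^2\int_{\mathcal Y}|J_{t_j}|^2\ \ll\ \|\nu_1f_1\cdot\nu_2f_2\|_2^2
\ \le\ \|\nu_1f_1\|_4^2\,\|\nu_2f_2\|_4^2 .
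\end{equation}
The quantity $\|\nu f\|_4^4$ is the boundary 4-point function of $\phi$, tested against $f,f,\bar f,\bar f$. We need to estimate it for suitable $f$.

\section{Wave packets}
\label{sec:packets}

In this section and the next, $X$ is any measure space on which $G$ acts preserving the measure. We fix $\Delta$, put $\sigma=\re\Delta$, and let $\nu:I_\Delta\to L^4(X)$ be a $G$-map with
\begin{equation}\label{apriori}
\|\nu f\|_4\le\|f\|_{C^\ell}.
\end{equation}
Constants may depend on $d,\Delta,\ell$, but not on $X$ or $\nu$. Since $\nu$ is continuous, each $\nu f$ is a smooth vector in $L^4(X)$.

Let $R$ be a large parameter. A quantity is \emph{negligible} if it is $O(R^{-n})$ for every $n$. We write $A\lea B$ if $A\ll R^\eps B$ for every $\eps>0$, up to a negligible error.

From now on subscripts denote coordinates, and $x=(x_1,x_\perp)\in\RR\times\RR^{d-1}$. A \emph{$\tau\times\rho$ box} is a set $Q=p+[-\tau,\tau]\times[-\rho,\rho]^{d-1}$, and we put $|Q|=\tau\rho^{d-1}$. A \emph{packet} of frequency $\omega$ on $Q$ is a function
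\[
f(x)=A\Big(\frac{x_1-p_1}{\tau},\frac{x_\perp-p_\perp}{\rho}\Big)e^{i\omega x_1}.
\]
The amplitude $A$ ranges over a bounded subset of $C_c^\infty(\RR^d)$, that is, a set with a common compact support and common bounds on each derivative. Estimates are asserted for every such subset, with constants depending on it. The sides of a box therefore matter only up to bounded factors. Our packets lie in a bounded region, have frequency $O(R)$, and have sides $\gg1/R$. Their $C^\ell$ norms are thus $O(R^\ell)$.

We shall decompose packets as $f=\sum a_\alpha f_\alpha$, with $f_\alpha$ a packet on $Q_\alpha$. The \emph{mass} of such a decomposition is $\sum|a_\alpha|^2|Q_\alpha|$. A smooth partition of unity \emph{cuts} a packet on $Q$ into packets of the same frequency on a grid of smaller boxes, with mass $O(|Q|)$. Pieces that vanish are discarded. We can also \emph{thicken} a packet.

\begin{lemma}\label{lem:thick}
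Let $f$ be a packet of frequency $\omega$ on a $\tau\times\rho$ box $Q$, let $\tau\le\tau'\le1$, and let $\eps>0$. Up to an error negligible in $C^\ell$,
\[
f=\frac{\tau}{\tau'}\sum_{|n|\le R^\eps\tau'/\tau}f_n .
\]
Here $f_n$ is a packet of frequency $\omega+cn/\tau'$ on the concentric $\tau'\times\rho$ box, and $c>0$ is a constant. The mass is $O(R^\eps|Q|)$.
\end{lemma}

\begin{proof}
Expand the amplitude in a Fourier series in $x_1$, on an interval of length $2\pi\tau'/c$ centred at $p_1$, with $c$ small. Multiply the series by a cutoff at scale $\tau'$ that is supported in this interval and equals $1$ on the support of $f$. The $n$th coefficient is a constant times $(\tau/\tau')\hat A(cn\tau/\tau',\cdot)$, where $\hat A$ is the Fourier transform in the first variable. The functions $\hat A(\zeta,\cdot)$ form a bounded set and decay rapidly in $\zeta$, with all their derivatives.
\end{proof}

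We identify an element of the Lie algebra with a conformal vector field $V$, acting on $I_\Delta$ as $V\cdot\nabla+(\Delta/d)\operatorname{div}V$. These fields are spanned by the constants, the rotations, the dilatation $x$, and
\[
S_b(x)=2(b\cdot x)x-|x|^2b .
\]
We say that $u\in L^p(X)$ has \emph{$V$-frequency $\mu\pm\Omega$} if $\mu$ is real and
\[
\|(V-i\mu)^nu\|_p\ll_nR^{O(1)}\Omega^n\qquad(n\ge0),
\]
with the exponent $O(1)$ independent of $n$. Suppose that $u,u'\in L^4$ have $V$-frequencies $\mu\pm\Omega$ and $\mu'\pm\Omega$. By the Leibniz rule and H\"older's inequality, $u\overline{u'}\in L^2$ then has $V$-frequency $(\mu-\mu')\pm\Omega$.

\begin{lemma}\label{lem:freq}
Let $f$ be a packet of frequency $\omega$ on a $\tau\times\rho$ box $Q$. Suppose that on $Q$
\[
|V_1|\ll\Omega\tau,\qquad|V_\perp|\ll\Omega\rho,\qquad|\omega V_1-\mu|\ll\Omega .
\]
Then $\nu f$ has $V$-frequency $\mu\pm\Omega$.
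\end{lemma}

\begin{proof}
In the coordinates that turn $Q$ into $[-1,1]^d$, the operator $V-i\mu$ acts on the amplitude as
\[
\tau^{-1}V_1\partial_1+\rho^{-1}V_\perp\cdot\nabla_\perp
+(\Delta/d)\operatorname{div}V+i(\omega V_1-\mu).
\]
The functions $\tau^{-1}V_1$, $\rho^{-1}V_\perp$ and $\omega V_1-\mu$ are polynomials of degree at most 2 that are $O(\Omega)$ on the cube. Their coefficients are therefore $O(\Omega)$, and so are those of $\operatorname{div}V$. Thus $\Omega^{-n}(V-i\mu)^nf$ is a packet for each $n$, and \eqref{apriori} applies.
\end{proof}

We call two functions in $L^2(X)$ \emph{almost orthogonal} if their inner product is negligible.

\begin{lemma}\label{lem:orth}
Let $W,W'\in L^2(X)$ have $V$-frequencies $\mu\pm\Omega$ and $\mu'\pm\Omega$. If $|\mu-\mu'|\gg R^\eps\Omega$ for a fixed $\eps>0$, they are almost orthogonal.
\end{lemma}

\begin{proof}
Since $V$ is skew-symmetric,
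\[
i(\mu'-\mu)\langle W,W'\rangle=\langle(V-i\mu)W,W'\rangle+\langle W,(V-i\mu')W'\rangle .
\]
Iterating $n$ times gives $\langle W,W'\rangle\ll_nR^{O(1)-n\eps}$.
\end{proof}

This will be used in the following way. Suppose that each of $R^{O(1)}$ functions $W_\alpha$ is almost orthogonal to all but $n$ of them. Then $\|\sum W_\alpha\|_2^2\le n\sum\|W_\alpha\|_2^2$, up to a negligible error.

\section{Estimate of the 4-point function}
\label{sec:4pt}

Fix $\kappa>\max(d-3,0)$ and put $\Lambda(R,\theta)=1+R^{\kappa-1}/\theta$.

\begin{proposition}\label{prop:L4}
Let $\eta,\gamma>0$. Let $f$ be a packet of frequency $R\ge1$ on a $\theta\times1$ box, where $R^{\eta-1}\le\theta\le1$. Then
\begin{equation}\label{L4}
\|\nu f\|_4^4\ll R^{2d-4\sigma+\gamma}\,\theta^2\,\Lambda(R,\theta).
\end{equation}
\end{proposition}

Translations do not change $\|\nu f\|_4$, and replacing $f(x)$ by $f(x/\rho)$ multiplies it by $\rho^\sigma$. So \eqref{L4} is equivalent to
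\begin{equation}\label{L4s}
\|\nu f\|_4^4\ll\omega^{2d-4\sigma}\,|Q|^2\,(\omega\rho)^\gamma
\Big(1+\frac{(\omega\rho)^\kappa}{\omega\tau}\Big)
\end{equation}
for packets of frequency $\omega$ on $\tau\times\rho$ boxes $Q$ with $\tau\ll\rho$ and $\omega\tau\gg(\omega\rho)^\eta\gg1$.

The proposition becomes stronger as $\eta$ decreases, so we may assume that
\begin{equation}\label{eta}
\eta\le\beta\min(1,\kappa+3-d),\qquad\text{where }\beta=\min(1/3,\kappa/d).
\end{equation}
Keeping $\kappa$ and $\eta$ fixed, call $\gamma>0$ \emph{admissible} if \eqref{L4} holds. By \eqref{apriori}, some large $\gamma$ is admissible. We shall show that if $\gamma$ is admissible, then so is every number greater than $(1-\eta/2)\gamma$. Finitely many repetitions then reach any positive exponent.

Assume, then, that $\gamma$ is admissible. For the rest of this section put
\[
\cN=R^{2d-4\sigma},\qquad\rho=R^{-\eta/2},\qquad\tau_0=R^{\eta-1},\qquad N=R^\beta .
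\]

\subsection{Separating the two points}

It suffices to prove a bilinear estimate. Let $f,f'$ be packets of frequency $R$ on the $\theta\times1$ box centred at $0$, with supports at distance $\gg1$. We claim that
\begin{equation}\label{bil}
\|\nu f\cdot\overline{\nu f'}\|_2^2\lea\cN\theta^2(R\rho)^\gamma\Lambda(R,\theta).
\end{equation}

To see that this suffices, apply the partition of Appendix \ref{app:whitney} to $f(x)\overline{f(x')}$, with smallest scale $1/R$. It writes $|\nu f|^2$ as a sum of terms $\nu(\chi f)\overline{\nu(\chi'f)}$ at $O(\log R)$ scales $r$. At scale $r$ the two factors are packets on a $\min(\theta,r)\times r$ box $Q_r$, and there are $O(\theta/|Q_r|)$ terms.

For $r>1/R$, a translation and a dilatation bring a term to the form \eqref{bil}, with parameters $R'=Rr$ and $\theta'=\min(\theta/r,1)\gg R'^{\,\eta-1}$. Moreover,
\[
\Lambda(R',\theta')\ll1+R^{\kappa-1}/\theta+R'^{\,\kappa-1}\ll\Lambda(R,\theta).
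\]
The $L^2$ norm of the term is therefore $\lea|Q_r|\,(\cN(R\rho)^\gamma\Lambda(R,\theta))^{1/2}$. For $r=1/R$ the same bound follows from \eqref{apriori} by dilatation. The triangle inequality now bounds $\|\nu f\|_4^4$ by the right-hand side of \eqref{bil}. As $R\rho=R^{1-\eta/2}$, this is the required improvement.

\subsection{Reduction to one slab}

To prove \eqref{bil}, apply Appendix \ref{app:whitney} to the variables $x_1,x_1'$ alone, with smallest scale $\tau_0$. This splits $\nu f\cdot\overline{\nu f'}$ into $O(\log R)$ sums
\[
\sum_{s\in\tau\ZZ,\ |s|\ll\theta}W_s,\qquad W_s=\nu f_s\cdot\overline{\nu f'_s},
\qquad\tau_0\le\tau\ll\theta .
\]
Here $f_s,f'_s$ are packets on the $\tau\times1$ box centred at $se_1$. If $\tau>\tau_0$, then $|x_1-x_1'|\gg\tau$ on the product of their supports. In all cases
\begin{equation}\label{room}
R\tau\rho^2\ge1 .
\end{equation}

Let $0<\eps<\eta/2$ and $|s-s'|\ge R^\eps\tau$. We show that $W_s$ and $W_{s'}$ are almost orthogonal. In this case $\tau\ll R^{-\eps}$, so the supports of $f_{s'}$ and $f'_{s'}$ are separated in $x_\perp$. (For $d=1$ this means that $W_{s'}=0$.) Cut all four packets into $\tau\times\rho$ boxes. There are $R^{O(1)}$ resulting products, so it is enough to compare them in pairs.

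Take a product coming from $W_{s'}$, with centres $q,q'$. Put $b=q-q'$, so that $b_1=0$ and $|b|\asymp1$. The field $V(x)=S_b(x-se_1)$ has
\[
V_1=2(b\cdot x)(x_1-s),\qquad V_\perp=O(1).
\]
By Lemma \ref{lem:freq} and \eqref{room}, every product coming from $W_s$ has $V$-frequency $0\pm R\tau$. The chosen product has $V$-frequency
\[
2R(s'-s)|b|^2\pm(R\tau+R\rho|s-s'|).
\]
Lemma \ref{lem:orth} gives the assertion.

It follows that $\|\sum W_s\|_2^2\lea(\theta/\tau)\max_s\|W_s\|_2^2$. After a translation we may take $s=0$. It remains to prove
\begin{equation}\label{slab}
\|W_0\|_2^2\lea\cN\,\tau\,(R\rho)^\gamma\,(\theta+R^{\kappa-1}).
\end{equation}

\subsection{The case $\tau>\tau_0$}

Put $\tau'=\min(\tau,\rho)$, and cut $f_0,f_0'$ into \emph{coarse} packets on $\tau'\times\rho$ boxes. We claim that each product of two coarse packets is almost orthogonal to all but $\lea1$ such products.

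To check this, cut further into \emph{fine} packets on $\tau\rho\times\rho$ boxes. By Lemma \ref{lem:freq} and \eqref{room}, a fine product with centres $p,p'$ has $V$-frequency $R(V_1(p)-V_1(p'))\pm\Omega$ for each of the following fields, where $j>1$:
\begin{equation}\label{table}
\begin{array}{c|cccc}
V&x&S_{e_j}&x_je_1-x_1e_j&-S_{e_1}\\ \hline
V_1&x_1&2x_1x_j&x_j&|x_\perp|^2-x_1^2\\
\Omega&R\tau\rho&R\tau\rho&R\rho&R\rho
\end{array}
\end{equation}
Put $h=p-p'$ and $m=(p+p')/2$. Then $|h|\asymp1$, $|h_1|\asymp\tau$ and $|m_1|\ll\tau$. Let $\delta$ denote the difference between the values of a quantity for two fine products. By Lemma \ref{lem:orth}, the two are almost orthogonal unless
\begin{align*}
|\delta h_1|&\lea\tau\rho,&|\delta(m_1h_\perp+h_1m_\perp)|&\lea\tau\rho,\\
|\delta h_\perp|&\lea\rho,&|\delta(m_\perp\cdot h_\perp-m_1h_1)|&\lea\rho .
\end{align*}
These conditions imply
\[
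|h_\perp\,\delta m_1+h_1\,\delta m_\perp|\lea\tau\rho,\qquad
|h_\perp\cdot\delta m_\perp-h_1\,\delta m_1|\lea\rho .
\]
Take the scalar product of the first expression with $h_\perp$, and subtract $h_1$ times the second. The result is $|h|^2\delta m_1$, so $|\delta m_1|\lea\tau\rho$. Since $|h_1|\asymp\tau$, the first inequality then gives $|\delta m_\perp|\lea\rho$. Thus both centres agree up to $\lea\tau\rho\ll\tau'$ in the first coordinate, and up to $\lea\rho$ in the others. This proves the claim.

Apply H\"older's inequality and \eqref{L4s} to each coarse product. Both decompositions have mass $O(\tau)$, so
\[
\|W_0\|_2^2\lea\cN\tau^2(R\rho)^\gamma\Big(1+\frac{(R\rho)^\kappa}{R\tau'}\Big).
\]
If $\tau'=\tau$, then $\tau$ times the last bracket is at most $\tau+R^{\kappa-1}$. If $\tau'=\rho$, it is $\ll\tau(1+R^{\kappa-1})$. Since $\tau\ll\theta\le1$, both cases give \eqref{slab}.

\subsection{The case $\tau=\tau_0$}

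For $d=1$ and large $R$ this term vanishes, so let $d>1$. Both points are now close to the hyperplane $x_1=0$, and the argument above no longer determines $m_\perp$. We thicken the packets in two stages.

\emph{First stage.} Cut $f_0,f_0'$ into $\tau_0\times N^{-1}$ boxes, and thicken to $(N/R)\times N^{-1}$ boxes. This is possible because $\eta\le\beta$. We obtain decompositions of mass $\lea\tau_0$ into packets $f_{p,\omega}$ and $f'_{p',\omega'}$. Their centres lie on a grid of spacing $1/N$ in the hyperplane, and $|p-p'|\asymp1$. Their frequencies are $\asymp R$ and lie on a grid of spacing $\asymp R/N$.

Apply Lemma \ref{lem:freq} with $\Omega=R/N$ to the constant field $e_1$ and to the fields in the last two columns of \eqref{table}. All of them have $V_1=O(1)$ and $V_\perp=O(N/R)$ on our boxes. The frequencies of $\nu f_{p,\omega}\cdot\overline{\nu f'_{p',\omega'}}$ are, up to $\pm R/N$,
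\begin{equation}\label{moment}
\omega-\omega',\qquad\omega p-\omega'p',\qquad\omega|p|^2-\omega'|p'|^2 .
\end{equation}

Suppose that these are prescribed up to $\lea R/N$, and that $p$ is given. Linear combinations of \eqref{moment} give $\omega'(p-p')$ and $\omega'|p-p'|^2$ to the same accuracy. Their ratio determines $p'$ up to $\lea1/N$. Then $\omega'$ and $\omega$ are determined up to $\lea R/N$. There are $O(N^{d-1})$ choices of $p$. Hence each product is almost orthogonal to all but $\lea N^{d-1}$ products.

\emph{Second stage.} Fix one product. Let $g\in G$ be the translation by $-p$, followed by the special conformal transformation
\[
\frac{x}{|x|^2}\mapsto\frac{x}{|x|^2}-\frac{p'-p}{|p'-p|^2}.
\]
Then $gp=0$ and $gp'=\infty$. Let $w\in G$ be the involution
\begin{equation}\label{w}
w(x)=(x_1,\dots,x_{d-1},-x_d)/|x|^2 .
\end{equation}
The elements $g$ and $wg$ range over a compact set and preserve the half-space $x_1>0$.

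Near $0$ we thus have $(g^{-1}x)_1=x_1Z(x)$, with $Z\asymp1$ uniformly smooth. On the $(N/R)\times N^{-1}$ box centred at $0$, the phase $\omega x_1(Z(x)-Z(0))$ is bounded, as are all its derivatives in the rescaled coordinates. It can be absorbed in the amplitude. Hence $u=gf_{p,\omega}$ is a packet on this box, of frequency $\omega Z(0)\asymp R$. The same argument applies to $u'=wgf'_{p',\omega'}$. By invariance, our product has the same norm as $\nu u\cdot\overline{w\nu u'}$.

Thicken $u,u'$ to the $(N^2/R)\times N^{-1}$ box. Note that $N^2/R\le1/N$, because $\beta\le1/3$. We obtain packets $u_n,u'_{n'}$ whose frequencies $\omega_n,\omega'_{n'}\asymp R$ have spacing $\asymp R/N^2$. On this box $S_{e_1}=O(N^{-2})$. By Lemma \ref{lem:freq}, $\nu u_n$ has $e_1$-frequency $\omega_n\pm R/N^2$ and $S_{e_1}$-frequency $0\pm R/N^2$, and likewise for $u'_{n'}$.

Conjugation by $w$ interchanges $e_1$ and $-S_{e_1}$. So $\nu u_n\cdot\overline{w\nu u'_{n'}}$ has $e_1$-frequency $\omega_n\pm R/N^2$ and $S_{e_1}$-frequency $\omega'_{n'}\pm R/N^2$. Each of these products is therefore almost orthogonal to all but $\lea1$ of them.

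We bound these last products by H\"older's inequality and \eqref{L4s}. Thickening multiplies the mass by $\lea1$, so the two stages together give
\[
\|W_0\|_2^2\lea N^{d-1}\,\cN\tau_0^2\,(R/N)^\gamma\Big(1+\frac{(R/N)^\kappa}{N^2}\Big).
\]
By \eqref{eta} we have $R^\eta N^{d-1}\le R^\kappa$, $R^\eta N^{d-3-\kappa}\le1$ and $1/N\le\rho$. The right-hand side is thus $\ll\cN\tau_0(R\rho)^\gamma R^{\kappa-1}$. This proves \eqref{slab}, and with it Proposition \ref{prop:L4}. \qed

\section{Estimate of the triple products}
\label{sec:upper}

Fix a small $\eta>0$, and assume first that $T$ is large and $T^{1/3}\le U\le T^{1-\eta}$. With a small constant $c>0$, put
\begin{equation}\label{sides}
\tau=c/U,\qquad\rho=c\,(U/T)^{1/2}.
\end{equation}
Then $\tau\le\rho$. Let $Q$ be the $\tau\times\rho$ box centred at $0$. Let $a$ be a smooth even function that is non-increasing on $[0,\infty)$, equals $1$ on $[0,\frac12]$, and vanishes on $[1,\infty)$. In \eqref{bessel} we take
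\[
f(x)=e^{iTx_1}a(x_1/\tau)\prod_{i>1}a(x_i/\rho),\qquad
f_1=f\in I_{\Delta_1},\qquad f_2=wf\in I_{\Delta_2}.
\]
Here $w$ is given by \eqref{w}, or by $w(x)=1/x$ if $d=1$. Thus one packet sits at $0$ and the other at $\infty$. The third point ranges over
\[
\mathcal Y=\{y:\ |y_1-1|<c\tau+\rho^2,\ |y_\perp|<\rho/2\}.
\]
In Appendix \ref{app:phase} we show that, for $c$ small enough,
\begin{equation}\label{Jlower}
\int_{\mathcal Y}|J_t|^2\gg T^{-d}|Q|^3\qquad\text{for }|t-T|\le U .
\end{equation}

Since $T\tau\gg T^\eta$, the bound \eqref{L4s} applies to $\|\nu_1f\|_4$ and to $\|\nu_2wf\|_4=\|\nu_2f\|_4$. We insert it in \eqref{bessel} and use \eqref{bc}. The powers of $T$ that involve $\sigma_1,\sigma_2$ cancel, and we get
\begin{align*}
\sum_{|t_j-T|\le U}b_j
&\ll\frac{T^{d+\eps}}{|Q|}\Big(1+\frac{(T\rho)^\kappa}{T\tau}\Big)\\
&\ll T^{d+\eps}\,U\Big[(T/U)^{(d-1)/2}+(T/U)^{(d-3)/2}(TU)^{\kappa/2}\Big].
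\end{align*}
Taking $\kappa$ close to $\max(d-3,0)$ gives \eqref{result} for $U\le T^{1-\eta}$.

Adding windows of length $T^{1-\eta}$, and then dyadic ranges, gives the mean value in \eqref{conseq} up to a factor $T^{O(\eta)}$. This in turn gives \eqref{result} for $U\ge T^{1-\eta}$, again up to $T^{O(\eta)}$. As $\eta$ is arbitrary, Theorem \ref{thm:main} follows. \qed

\section{Totally geodesic hypersurfaces and lower bounds}
\label{sec:lower}

We now prove Theorem \ref{thm:sharp}. Use the hyperboloid model, and let $e$ be a spacelike vector with $e\cdot e=1$ and $e\cdot o=0$. Put $\xi_r=o\cosh r+e\sinh r$. On the sphere $S^d$,
\[
K_\Delta(\xi_r,x)=(\cosh r-z\sinh r)^{-\Delta},\qquad z=e\cdot x\in[-1,1].
\]
This is a holomorphic function of $r$ with values in $I_\Delta$ on the strip $|\im r|<\pi/2$. By Lemma \ref{lem:boundary}, for every eigenfunction $\psi$ the function $\psi^r(g)=\psi(g\xi_r)$ continues to this strip, with values in $C(X)$.

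Write $\phi^2=\sum a_j\psi_j$. For real $r$ we have $(\phi^r)^2=\sum a_j\psi_j^r$. The representations generated by the $\psi_j$ are mutually orthogonal. Projecting onto each of them, and onto the complement of their sum, shows that the expansion remains valid and orthogonal throughout the strip.

Now take $r=i(\pi/2-\delta)$ with $\delta\to0$. For a fixed non-constant eigenfunction, Gauss's formula for the hypergeometric function near $1$ gives
\begin{equation}\label{hilbert}
\|\psi^r\|_2^2=\|\psi\|_2^2\,\Phi_\Delta(2r)
=\|\psi\|_2^2\;{}_2F_1(\Delta,\bar\Delta;\tfrac{d+1}2;\cos^2\delta)\asymp\delta^{1-d}.
\end{equation}

We also need a bound that is uniform in $t=t_j\ge1$. Put $\zeta=\sin\delta-iz\cos\delta$. Then $|\zeta|\le1$, $|\zeta|\asymp\delta+|z|$, and $|\arg\zeta|\le\pi/2-\sin\delta/|\zeta|$. Since $d>1$, the distribution of $z$ on $S^d$ has bounded density. Using the map $\iota_j$, we find
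\[
\|\psi_j^r\|_2^2\ll e^{\pi t}\int_{-1}^1|\zeta|^{-d}e^{-2t\sin\delta/|\zeta|}\,dz
\ll e^{\pi t-t\delta/2}(t\delta)^{1-d}.
\]
Therefore
\[
\|\phi^r\|_4^4\ll\delta^{1-d}\Big(1+\sum_{t_j\ge1}b_j\,t_j^{-2}e^{-t_j\delta/2}\Big).
\]
By partial summation, for any $\alpha>2$,
\begin{equation}\label{abel}
\sum_{t_j\le T}b_j=o(T^\alpha)\quad\Longrightarrow\quad
\|\phi^r\|_4^4=o(\delta^{3-d-\alpha}).
\end{equation}
But $\|\phi^r\|_4^4\gg\|\phi^r\|_2^4\gg\delta^{2-2d}$ by \eqref{hilbert}. This excludes $\alpha=d+1$ and proves the first assertion. It also proves the second when $d\le3$.

For the remaining case, choose $o$ and $e$ so that the hypersurface lifts to $\xi\cdot e=0$. Let $G'=\SO_0(1,d)$ be the stabilizer of $e$. The quotient $X'=(\Gamma\cap G')\backslash G'$ is compact. The average
\[
\int_{X'}\phi(h\xi)\,dh=p(\xi\cdot e)
\]
is a $G'$-invariant eigenfunction. The function $p$ is real and bounded on $\RR$, has $p(0)\ne0$, and satisfies
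\[
(1+s^2)p''+(d+1)s\,p'+\Delta_1\bar\Delta_1\,p=0 .
\]

This equation has regular singular points at $\pm i$ and $\infty$. The exponents at $\pm i$ are $0$ and $(1-d)/2$. If $p$ were regular at $i$, then by reality it would be regular at $-i$, and so it would be a polynomial. Being bounded on $\RR$, it would be a non-zero constant, which is impossible since $\Delta_1\bar\Delta_1>0$. Hence
\begin{equation}\label{sing}
|p(s)|\asymp|s-i|^{(1-d)/2}\qquad\text{as }s\to i\text{ in }|\im s|<1 .
\end{equation}

For a vector $n$ in the $(d+1)$-dimensional space $e^\perp$, let $g_n$ be the exponential of $\xi\mapsto(\xi\cdot n)e-(\xi\cdot e)n$. These generators span a complement to the Lie algebra of $G'$. With $|n|$ a Euclidean norm, $g_n^{-1}e=e+n+O(|n|^2)$. For $|n|\le c\delta$ and $0\le y\le\pi/2-\delta$ we thus have
\[
g_n\xi_{iy}\cdot e=i\,(1+O(c^2\delta^2))\sin y+O(c\delta)\cos y,
\]
where both error terms are real. If $c$ is small, this path stays in $|\im s|<1$ and ends at distance $\asymp\delta^2$ from $i$. Analytic continuation along it and \eqref{sing} give
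\[
\Big|\int_{X'}\phi^r(hg_n)\,dh\Big|=|p(g_n\xi_r\cdot e)|\gg\delta^{1-d}.
\]

For $n$ in a fixed small ball, $(h,n)\mapsto hg_n\in X$ is a local diffeomorphism of bounded multiplicity, with Jacobian $\asymp1$. Applying H\"older's inequality on $X'$ and integrating over $|n|\le c\delta$, we obtain
\[
\|\phi^r\|_4^4\gg\delta^{d+1}\,\delta^{4(1-d)}=\delta^{5-3d}.
\]
This excludes $\alpha=2d-2$ in \eqref{abel} and completes the proof of Theorem \ref{thm:sharp}. \qed

\section{Triple product $L$-functions}
\label{sec:L}

Let $X$ be the quotient of $\PGL_2(F)\backslash\PGL_2(\mathbb A_F)$ by the standard maximal compact subgroups at the finite places. It has finite volume. At each infinite place $v$ it carries an action of our group $G$, with $d_v=1$ if $v$ is real and $d_v=2$ if $v$ is complex. Let $\phi_1,\phi_2,\psi$ be the normalized spherical vectors of $\pi_1,\pi_2,\pi$. Being cusp forms, they are bounded. Write their conformal dimensions at $v$ as $\Delta_{1,v},\Delta_{2,v},\Delta_{3,v}$, with real parts $\sigma_{i,v}\ge d_v/2$ and with $t_v=\im\Delta_{3,v}\ge0$.

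We use three known facts, in which $L$ denotes the product over the finite places. First, $\sigma_{i,v}\le d_v(\frac12+\frac7{64})$ \cite{BB}. Second, $L(1,\mathrm{Ad}\,\pi)\ll\mathcal C^\eps$ \cite{Brumley}. Third, Ichino's formula \cite{Ichino} for spherical vectors reads
\begin{equation}\label{ichino}
\Big|\int_X\phi_1\phi_2\psi\Big|^2=\mathrm{const}\cdot
\frac{L(\frac12,\pi_1\times\pi_2\times\pi)}{L(1,\mathrm{Ad}\,\pi)}\prod_{v\mid\infty}\Theta_v .
\end{equation}
The constant is positive and independent of $\pi$. The factor $\Theta_v$ is the integral over $H_{d_v+1}$ of the product of the three spherical functions.

This integral is the theta symbol of \cite{KL}. Splitting the three propagators by \eqref{split}, and using \eqref{3pt} and then \eqref{gauge}, gives
\[
\Theta_v=\mathrm{const}\cdot C(\Delta_{1,v},\Delta_{2,v},\Delta_{3,v})\,
C(\bar\Delta_{1,v},\bar\Delta_{2,v},\bar\Delta_{3,v}).
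\]
All the integrals converge absolutely, because $7/64<1/6$.

Let $\mathcal V$ be the set of infinite places at which $t_v$ exceeds a large constant. Outside $\mathcal V$ the parameters lie in a compact set on which $C$ has no zeros or poles, so $\Theta_v\asymp1$. For $v\in\mathcal V$ unitarity forces $\sigma_{3,v}=d_v/2$, and \eqref{stirling} gives $\Theta_v\asymp t_v^{d_v-3}e^{-\pi t_v}$.

Apply Lemma \ref{lem:boundary} at the places of $\mathcal V$ in turn. By its last assertion, each application preserves invariance and the eigenvalue equations at the other places. We obtain equivariant multilinear maps $\nu_1,\nu_2$ with
\[
\|\nu_i((f_v)_{v\in\mathcal V})\|_\infty\ll\prod_{v\in\mathcal V}\|f_v\|_{C^\ell}.
\]
Similarly, $\psi$ gives a fixed multiple of an isometry from $\bigotimes_{v\in\mathcal V}L^2(\RR^{d_v})$ into $L^2(X)$. The uniqueness theorem, applied one place at a time, gives \eqref{cj} with right-hand side $c_\pi\prod_{v\in\mathcal V}\cT_v$. Comparing its value on spherical vectors with \eqref{ichino}, we find
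\[
\frac{L(\frac12,\pi_1\times\pi_2\times\pi)}{L(1,\mathrm{Ad}\,\pi)}
\asymp|c_\pi|^2\prod_{v\in\mathcal V}t_v^{2(\sigma_{1,v}+\sigma_{2,v}-d_v)}.
\]

At each $v\in\mathcal V$ take the packets of section \ref{sec:upper} with $T=t_v$ and $U=t_v^{1/3}$, so that $|Q_v|\asymp t_v^{-d_v/3}$. The constant in Proposition \ref{prop:L4} does not depend on $\nu$. We may therefore apply it to one argument of $\nu_i$ after another, keeping the other arguments fixed. Since $d_v\le2$, we can take $\kappa$ arbitrarily small. This gives
\[
\|\nu_i((f_v))\|_4^2\ll\prod_{v\in\mathcal V}t_v^{d_v-2\sigma_{i,v}+\eps}|Q_v| .
\]
The function $J$ in \eqref{bessel} is now a product over $\mathcal V$, and \eqref{Jlower} applies to each factor. Hence
\[
\frac{L(\frac12,\pi_1\times\pi_2\times\pi)}{L(1,\mathrm{Ad}\,\pi)}
\ll\prod_{v\in\mathcal V}\frac{t_v^{d_v+\eps}}{|Q_v|}
\ll\prod_{v\mid\infty}(1+t_v)^{4d_v/3+\eps}.
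\]
As $\mathcal C\asymp\prod_v(1+t_v)^{8d_v}$, Theorem \ref{thm:L} follows. \qed

\appendix

\section{A partition of unity}
\label{app:whitney}

We need a smooth Whitney decomposition whose terms are products. Let $0<r_0\le1$. For $x,x'$ in a fixed bounded subset of $\RR^n$ there is a finite decomposition
\begin{equation}\label{whitney}
1=\sum_r\sum_\alpha\chi_{r,\alpha}(x)\,\chi'_{r,\alpha}(x'),\qquad r=2^kr_0\ll1,\quad k\ge0,
\end{equation}
with the following properties. Both factors are real bump functions at scale $r$ about a common point of $r\ZZ^n$, with amplitudes in a bounded set. Each point carries $O(1)$ terms. For $r>r_0$ the two supports are at distance $\gg r$.

To construct it, choose a real smooth $\chi$, supported in $[-1,1]^n$, whose integer translates sum to $1$. Put
\[
E_r(x,x')=\sum_{|m-m'|_\infty\le10}\chi(x/r-m)\,\chi(x'/r-m'),\qquad m,m'\in\ZZ^n .
\]
Then $E_r=1$ for $|x-x'|_\infty\le8r$, and $E_r=0$ for $|x-x'|_\infty>12r$. Hence $E_r-E_{r/2}=E_r(1-E_{r/2})$, and
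\[
1=E_{r_0}+\sum_{r>r_0}E_r(1-E_{r/2}).
\]
The factor $1-E_{r/2}$ is the corresponding sum over $|m-m'|_\infty>10$, whose terms have separated supports. Multiplying out gives \eqref{whitney}.

\section{An oscillatory integral}
\label{app:phase}

We prove \eqref{Jlower}, in the notation of section \ref{sec:upper}. Note that $\rho\to0$ and $t\rho^2\to\infty$ as $T\to\infty$, while $t\tau\rho^2\le2c^3$. Until $c$ is fixed, implied constants are independent of it.

\subsection{The phase}

In \eqref{T}, write the three points as $u$, $v/|v|^2$ and $y$. Put
\[
D(u,v)=(1-2u\cdot v+|u|^2|v|^2)^{1/2}=|v|\,\big|u-v/|v|^2\big| .
\]
All powers of $|v|$ cancel, and the reflection in \eqref{w} does not change $f$. We get
\[
J_t(y)=\iint f(u)f(v)\,B(u,v,y)\,e^{itP}\,du\,dv,\qquad
P=\log\frac{|y-u|\,D(y,v)}{D(u,v)} .
\]
Here $B$ is smooth near $(0,0,e_1)$, equals $1$ at that point, and is independent of $t$.

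Write $y_1=1+s$, so that $|s|\le2\rho$. Let $P_0$ be the value of $P$ at $u_1=v_1=0$. Consider the power series of $P-P_0$ in $u,v,s,y_\perp$. Every monomial contains $u_1$ or $v_1$, and has even degree in $(u_\perp,v_\perp,y_\perp)$. The terms of degree at least 3 are therefore $O(\tau\rho^2)$. Those of lower degree can be read off from
\[
\log(1+s-u_1)+\log(1-(1+s)v_1)-\log(1-u_1v_1).
\]
The result is
\[
P=P_0-(u_1+v_1)+s(u_1-v_1)-\tfrac12(u_1-v_1)^2+O(\tau\rho^2).
\]
This error bound, like those below, also holds for all derivatives in the rescaled variables $u_1/\tau$, $v_1/\tau$, $u_\perp/\rho$, $v_\perp/\rho$. Since $|t-T|\tau\le c$, we obtain
\begin{equation}\label{integrand}
B\,e^{iT(u_1+v_1)+itP}=e^{itP_0}\,e^{i(\mu z-\lambda z^2/2)}\,(1+O(c)),
\end{equation}
where
\[
z=(u_1-v_1)/\tau,\qquad\lambda=t\tau^2,\qquad\mu=t\tau s,\qquad|\mu|\le2c(1+\lambda).
\]

\subsection{The integrals over $u_\perp$ and $v_\perp$}

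These are absent if $d=1$. Taylor expansion gives
\[
P_0=\log y_1+\tfrac12|u_\perp+v_\perp-y_\perp|^2+O(\rho^3).
\]
For fixed $u_\perp$, the phase thus has a single critical point in a large fixed ball of the variable $v_\perp/\rho$. It is a non-degenerate minimum, located at $v_\perp=y_\perp-u_\perp+O(\rho^2)$.

The critical value is exactly $\log y_1$. Indeed, with $p=u_\perp-y_\perp$ and $q=v_\perp/|v_\perp|^2-y_\perp$,
\[
e^{2P_0}=\frac{(y_1^2+|p|^2)(y_1^2+|q|^2)}{|p-q|^2}
=y_1^2+\frac{y_1^4+2y_1^2\,p\cdot q+|p|^2|q|^2}{|p-q|^2}\ \ge\ y_1^2 .
\]
Equality holds at $q=-y_1^2p/|p|^2$, which corresponds to $|v_\perp|\ll\rho$. If $p=0$, it holds at $v_\perp=0$.

We apply stationary phase in $v_\perp/\rho$, with large parameter $t\rho^2$. The remaining integral over $u_\perp$ does not oscillate. For $T$ large in terms of $c$, \eqref{integrand} gives
\begin{multline}\label{afterSP}
|J_t(y)|=\tau^2\rho^{d-1}(2\pi/t)^{(d-1)/2}\\
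\times\Big|\iint a(z_1)a(z_2)\,e^{i(\mu z-\lambda z^2/2)}\,(A_0+O(c))\,dz_1dz_2\Big|,
\end{multline}
where $z=z_1-z_2$ and $A_0=\prod_{i>1}(a*a)(y_i/\rho)\ge2^{1-d}$. The error is $O(c)$ in the $C^1$ norm in $z_1,z_2$, because $P_0$ does not depend on these variables.

\subsection{The integrals over $u_1$ and $v_1$}

By van der Corput's second derivative test, the error contributes $O(c(1+\lambda)^{-1/2})$ to the double integral in \eqref{afterSP}. The main term is $A_0E(\lambda,\mu)$, where
\[
E(\lambda,\mu)=\int(a*a)(z)\,e^{i(\mu z-\lambda z^2/2)}\,dz .
\]
We claim that $|E|\gg(1+\lambda)^{-1/2}$ when $c$ is small.

For $\lambda$ greater than some $\lambda_0\ge1$ this follows from stationary phase. The critical point $z=\mu/\lambda$ has $|z|\le4c$, and $a*a\ge\frac12$ there.

For $\lambda\le\lambda_0$ it is enough, by continuity, to show that $E(\lambda,0)\ne0$. This is clear for $\lambda=0$. For $\lambda>0$,
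\[
-\im E(\lambda,0)=\sqrt{2/\lambda}\int_0^\infty
\frac{(a*a)(\sqrt{2x/\lambda})}{\sqrt x}\,\sin x\,dx .
\]
The function $a*a$ is non-increasing on $[0,\infty)$, because $a$ is a positive superposition of indicator functions of centred intervals. The factor in front of $\sin x$ is therefore non-negative and non-increasing, and it decreases strictly near $0$. So the integral is positive, and the claim follows.

We now fix $c$ so small that the main term dominates. Then on $\mathcal Y$
\[
|J_t(y)|^2\gg\frac{\tau^4\rho^{2(d-1)}}{T^{d-1}(1+\lambda)} .
\]
By \eqref{sides}, the volume of $\mathcal Y$ is $\asymp(\tau+\rho^2)\rho^{d-1}\asymp(1+\lambda)\rho^{d-1}/(T\tau)$. The product of these two quantities is $T^{-d}|Q|^3$, which proves \eqref{Jlower}.

\end{document}
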